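# Random polynomials of large degree have full Galois group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu$ be a probability measure on $\mathbb Z$ that has finite mean and is not a point mass. We prove that a polynomial of degree $n$ with independent coefficients of law $\mu$ and nonzero end coefficients has Galois group $S_n$ with probability tending to $1$. This includes coefficients in $\{0,1\}$ or $\{\pm1\}$, where the statement was open even under the generalized Riemann hypothesis. The proof uses no $L$-functions. One ingredient is a sharp counting theorem: the number of integer polynomials of degree at most $n$ and Mahler measure at most $M$ is $e^{o(n)}$ if and only if $M=o(\sqrt n)$.

## 1. Introduction

Let $f=a_0+a_1x+\dots+a_nx^n$ have independent integer coefficients drawn from a fixed law, and let $n\to\infty$. Shmueli [Sh] showed that the moments of the number of roots of $f$ in $\mathbb Z_p^\times$ are asymptotically independent of the law, provided it is not constant modulo $p$. Shen [She] extended this to roots in extensions of $\mathbb Q_p$. The global question behind these local results is whether $f$ is irreducible with Galois group $S_n$, whatever the law. We answer it for all laws with finite mean.

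### Previous work

*Irreducibility.* Odlyzko and Poonen [OP] conjectured irreducibility for $0/1$ coefficients. Breuillard and Varjú [BV] treated every finitely supported nondegenerate law under the Riemann hypothesis for Dedekind zeta functions (GRH). They showed that, with probability $1-O(e^{-c\sqrt n/\log n})$, the polynomial is irreducible up to cyclotomic factors. They also showed that its Galois group contains $A_n$ with high probability.

Unconditionally, Bary-Soroker, Koukoulopoulos and Kozma [BKK], following [BK], obtained irreducibility and containment of $A_n$ for a class of laws that includes the uniform law on at least $35$ consecutive integers. Kogler [K] recently proved the Odlyzko–Poonen conjecture by an argument specific to $0/1$ coefficients. His error term for the noncyclotomic part is $O(e^{-cn/\log^4n})$.

Recent preprints, such as [L], assert a zero-free half-plane for every Dedekind zeta function. Such a result can replace GRH in the irreducibility argument of [BV]. We therefore do not claim qualitative irreducibility for identically distributed coefficients as new, although our proof is independent of those preprints.

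*The full symmetric group.* None of these works distinguishes $A_n$ from $S_n$. Bary-Soroker and Goldgraber [BG] did so when the range of the coefficients grows with $n$. For a fixed law, the best result is due to Blachar, Breuillard and Kozma [BBK]. They proved that the discriminant is a square with probability $O(1/\log n)$ if $\mu$ is finitely supported and $-\log\|\mu\|_2^2>12$. This condition requires more than $e^{12}>160000$ atoms.

### Results

Irreducibility is over $\mathbb Q$ unless stated otherwise.

**Theorem A.** *Let $\mu$ be a probability measure on $\mathbb Z$ that is not a point mass, with $\sum_a|a|\mu(a)<\infty$. Fix nonzero integers $a_0,a_n$, not depending on $n$, and let $a_1,\dots,a_{n-1}$ be independent with law $\mu$. Then*
$$\mathbb P\big(f\text{ is irreducible and }\operatorname{Gal}(f)=S_n\big)\longrightarrow1 .$$
*If $\mu$ has finite variance, this probability is $1-O(1/\log n)$, and*
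$$\mathbb P(f\text{ is reducible})=\mathbb P\big(f(1)f(-1)=0\big)+O(1/n).$$

By conditioning, the limit also holds if $a_0,a_n$ are drawn independently from fixed laws on $\mathbb Z\setminus\{0\}$. The error terms persist if those laws have finite support. In particular, almost all polynomials with coefficients $\pm1$ have Galois group $S_n$.

The coefficients need not be identically distributed. Fix $0<\eta\le 1/2$ and an integer $H\ge2$. Call a random integer *spread* if there are integers $b\ne b'$ with $|b-b'|\le H$, each of which it takes with probability at least $\eta$. Our standing hypothesis is:

> $(*)$ The coefficients $a_1,\dots,a_{n-1}$ are independent and spread, and $a_0,a_n$ are fixed integers with $1\le|a_0|,|a_n|\le H$.

The Mahler measure of $g=a\prod(x-\alpha_j)$ is $M(g)=|a|\prod\max(1,|\alpha_j|)$.

**Theorem B.** *There are $\varepsilon,c,C>0$, depending only on $\eta$ and $H$, such that under $(*)$ the following hold for all $n\ge3$.*

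1. *With probability at least $1-C/\log n$, the polynomial $f$ is separable and $\operatorname{Gal}(f)$ contains a transposition. In particular,*
$$\mathbb P(\operatorname{disc}f\text{ is a square})\le C/\log n.$$
2. *The probability that $M(f)\le\varepsilon n$ and $f$ does not have exactly one noncyclotomic irreducible factor, counted with multiplicity, is at most*
$$C\exp\!\Big(-cn\Big(\frac{\log\log n}{\log n}\Big)^3\Big).$$
3. *The probability that $M(f)\le\varepsilon n$ and $f$ is irreducible with imprimitive Galois group is at most $Cn^{-1/17}$.*

Part 1 removes the entropy hypothesis of [BBK] and needs no bound on $a_1,\dots,a_{n-1}$. For bounded coefficients the condition $M(f)\le \varepsilon n$ is automatic for large $n$. Part 2 then improves both the bound that [BV] obtain under GRH and Kogler's bound for $0/1$ coefficients.

Parts 2 and 3 rest on a deterministic result. Let $\mathcal N(n,M)$ be the number of nonzero $g\in\mathbb Z[x]$ with $\deg g\le n$ and $M(g)\le M$. Dubickas and Konyagin [DK] proved $\mathcal N(n,M)\le M^{(1+o(1))n}$ for $M\ge2$. Dubickas [Du] obtained a subexponential bound for polynomials whose measure is exactly a given integer below $n^{1/2-\delta}$. To our knowledge, no subexponential bound was known even for $\mathcal N(n,2)$.

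**Theorem C.** *There are absolute constants $C_0,T_0$ such that, for all $n\ge1$ and $T\ge T_0$,*
$$\mathcal N\Big(n,\frac{\sqrt n}{T}\Big)\le\exp\Big(C_0\,n\,\frac{\log\log T}{\log T}\Big).$$

For fixed $0<\delta<1/2$, exponentially many $0/1$ polynomials of degree at most $n$ have at most $\delta^2n$ terms, and each has measure at most $\delta\sqrt n$. Hence, for $M_n\ge1$, we have $\mathcal N(n,M_n)=e^{o(n)}$ if and only if $M_n=o(\sqrt n)$.

We do not expect the rate $1/\log n$ in Theorem A to be optimal, and we do not prove irreducibility for general laws of infinite mean.

### Method

If $f$ is reducible and $M(f)=o(n)$, some factor has measure $o(\sqrt n)$. By Theorem C there are few enough candidates for a union bound. A version of Theorem C over number fields rules out large blocks of imprimitivity, and a single prime rules out small blocks.

For the transposition we follow [BBK] in looking for a prime $p$ modulo which $f$ has one double root and no other repeated factor. The obstacle identified there is to exclude repeated factors of large degree. We remove it by using the fact that $f'\bmod p$ does not depend on $a_p,a_{2p},\dots$. This device comes from Poonen [P1, P2]; see also Bazlov [Ba] on squarefree polynomials with missing digits.

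### Conventions and standard facts

For a bounded holomorphic function on the unit disc, $\|\cdot\|_2$ is the $\ell^2$ norm of its Taylor coefficients. This equals its normalized $L^2$ norm on the unit circle.

The Mahler measure is multiplicative and satisfies $M(g)\le\|g\|_2$. Each $\mathcal N(n,M)$ is finite. A nonconstant irreducible $g\in\mathbb Z[x]$ has $M(g)=1$ exactly when $\pm g$ is $x$ or cyclotomic (Kronecker).

From Section 3 on, we assume $(*)$, constants may depend on $\eta$ and $H$, and $n$ is large in terms of them. A spread variable takes any given value with probability at most $1-\eta$. The same holds for any given residue modulo a prime $p>H$. In particular,
$$\mathbb P(f=g)\le e^{-\eta(n-1)}\quad\text{for every }g\in\mathbb Z[x].\tag{1}$$

## 2. Counting polynomials of small measure

If $q(0)=1$ and $\|qg\|_2$ is small, then most coefficients of an integer polynomial $g$ are determined, by rounding, from the preceding ones. This principle goes back to Pisot. By Szegő's theorem, the infimum of $\|qg\|_2$ over such $q$ is $M(g)$. The new point is that a small family of functions $q$ serves all $g$ at once.

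For $g\in\mathbb C[x]$ nonzero of degree at most $n$, we have
$$|g(z)|=M(g)\prod_{j=1}^n|1-\beta_jz|\qquad(|z|=1)\tag{2}$$
with $|\beta_j|\le1$. Indeed, take $\beta=\bar\alpha$ for each root with $|\alpha|\le1$, take $\beta=1/\alpha$ for the other roots, and pad with zeros.

**Lemma 1.** *For integers $1\le K\le n$ there is a set $\mathcal Q(n,K)$ of at most $(500n/K)^{2K}$ bounded holomorphic functions on the unit disc, each with $q(0)=1$, having the following property. For every nonzero $g\in\mathbb C[x]$ of degree at most $n$, some $q\in\mathcal Q(n,K)$ satisfies*
$$\|qg\|_2\le e^{84n/K}M(g).$$

*Proof.* Put $r=1-1/K$. With $\beta_j$ as in (2), set
$$U(\theta)=\sum_{j=1}^n\log|1-r\beta_je^{i\theta}|.$$
This is a smooth periodic function of mean zero. For $|w|\le1$ we have $|r-w|\le|1-rw|$, so
$$\Big|\frac{1-w}{1-rw}\Big|=\frac1{1+r}\Big|1+\frac{r-w}{1-rw}\Big|\le\frac2{1+r}\le e^{1/K}.$$
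Therefore
$$|g(e^{i\theta})|\le M(g)\,e^{U(\theta)+n/K}.\tag{3}$$

For $|w|<1$, the second derivative of $\log|1-we^{i\theta}|$ is at most $|1-we^{i\theta}|^{-2}$ in absolute value. The latter function has integral $2\pi/(1-|w|^2)$. Hence $\int_0^{2\pi}|U''|\le2\pi nK$.

For $j\in\mathbb Z/K\mathbb Z$ put $\theta_j=2\pi j/K$, and let $I_j$ be the arc of length $2\pi/K$ starting at $\theta_j$. Set
$$\omega_j=\frac{2\pi}K\int_{I_j}|U''|,\qquad\text{so that}\qquad\sum_j\omega_j\le4\pi^2n\le40n.$$
On $I_j$, the function $U$ differs from its linear interpolant by at most $\omega_j$. Also
$$|U(\theta_{j+1})-2U(\theta_j)+U(\theta_{j-1})|\le\omega_{j-1}+\omega_j.$$
Define integers $V_j=\lceil U(\theta_j)\rceil$, $W_j=\lceil\omega_j\rceil$ and $\Delta_j=V_{j+1}-2V_j+V_{j-1}$. Then
$$\sum_jW_j\le41n,\qquad\sum_j|\Delta_j|\le82n.\tag{4}$$

On $I_j$, let $v$ be $W_j$ plus the linear interpolant of $V_j$ and $V_{j+1}$. Then $U\le v\le U+1+2W_j$ on $I_j$. So the mean $\bar v$ of $v$ is at most $83n/K$. Define
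$$q(z)=\exp\Big(\frac1{2\pi}\int_0^{2\pi}\frac{e^{i\theta}+z}{e^{i\theta}-z}\,(\bar v-v(\theta))\,d\theta\Big).$$
This function is bounded and holomorphic in the disc, $q(0)=1$, and $|q|=e^{\bar v-v}$ almost everywhere on the circle. By (3), $|qg|\le M(g)e^{84n/K}$ almost everywhere there.

A periodic sequence is determined by its second differences up to an additive constant. So $v-\bar v$, and hence $q$, depends only on the vectors $(W_j)$ and $(\Delta_j)$. By (4), each of these vectors has at most $2^K\binom{82n+K}{K}\le(500n/K)^K$ possible values. ∎

In the next two statements, $E$ is a number field of degree $m$, and $\sigma$ runs over its $m$ embeddings into $\mathbb C$. The bounds do not depend on the discriminant of $E$.

**Lemma 2.** *Let $N\ge1$ and $T\ge2$. Let $q_\sigma$ be bounded holomorphic functions on the disc with $\prod_\sigma|q_\sigma(0)|=1$. The number of $g\in\mathcal O_E[x]$ of degree less than $N$, including $g=0$, with*
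$$\frac1m\sum_\sigma\|q_\sigma\,\sigma(g)\|_2^2\le\frac NT$$
*is at most $\exp\big(mN(4+\log T)/T\big)$.*

*Proof.* Define $\iota:\mathcal O_E\to\mathbb C^m$ by $\iota(a)=m^{-1/2}(q_\sigma(0)\sigma(a))_\sigma$. For $a\neq0$, the inequality of arithmetic and geometric means gives
$$|\iota(a)|^2\ge|N_{E/\mathbb Q}(a)|^{2/m}\ge1.$$
So $\Lambda=\iota(\mathcal O_E)$ is a lattice with minimal distance at least $1$ in a real subspace of dimension $m$. By packing balls of radius $1/2$, it has at most $(2s+3)^m\le5^{ms}$ points of norm less than $s+1$, for each integer $s\ge1$. With $t=m\log5+\log T$, it follows that
$$\Theta:=\sum_{u\in\Lambda}e^{-t|u|^2}\le\sum_{s\ge0}5^{ms}e^{-ts}=\frac1{1-1/T}\le e^{2/T}.$$

For every $y\in\mathbb C^m$ we have
$$\sum_{u\in\Lambda}e^{-t|u+y|^2}\le\Theta.\tag{5}$$
Indeed, projecting $y$ onto the real span of $\Lambda$ can only increase the sum. For $y$ in that span, (5) follows from Poisson summation, since the Fourier transform of a Gaussian is positive.

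Write $g=\sum_{j<N}g_jx^j$. Let $e_j(g)\in\mathbb C^m$ be the vector of $j$-th Taylor coefficients of the functions $m^{-1/2}q_\sigma\sigma(g)$. Then $e_j(g)-\iota(g_j)$ depends only on $g_0,\dots,g_{j-1}$. Summing over $g_{N-1},g_{N-2},\dots,g_0$ in this order and using (5), we get
$$\sum_g\exp\Big(-t\sum_{j<N}|e_j(g)|^2\Big)\le\Theta^N.$$
Each polynomial to be counted contributes at least $e^{-tN/T}$. So there are at most $e^{(t+2)N/T}$ of them, which gives the claim. ∎

**Proposition 3.** *There are absolute constants $C_0,T_0$ with the following property. Let $k\ge1$ and $T\ge T_0$. Let $M_\sigma>0$ be numbers whose geometric mean $\bar M$ is at most $\sqrt k/T$. Then the number of nonzero $g\in\mathcal O_E[x]$ with $\deg g\le k$ and $M(\sigma(g))\le M_\sigma$ for all $\sigma$ is at most*
$$\exp\Big(C_0\,mk\,\frac{\log\log T}{\log T}\Big).$$

*Proof.* Take $T_0=e^{168}$. If such a $g$ exists, the norm of its leading coefficient shows that $\bar M\ge1$. So we may assume $T\le\sqrt k$. Put $K=\lceil168k/\log T\rceil$. Then $K\le k$ and $K\le169k/\log T$.

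By Lemma 1, for each $g$ there are $q_\sigma\in\mathcal Q(k,K)$ with $\|q_\sigma\sigma(g)\|_2\le\sqrt T\,M_\sigma$. The number of possible tuples $(q_\sigma)$ is at most
$$\exp\Big(338\,mk\,\frac{\log(3\log T)}{\log T}\Big).$$
Fix a tuple and put $\tilde q_\sigma=(\bar M/M_\sigma)q_\sigma$. Then $\prod_\sigma\tilde q_\sigma(0)=1$ and
$$\|\tilde q_\sigma\sigma(g)\|_2^2\le T\bar M^2\le k/T.$$
By Lemma 2 with $N=k+1$, at most $\exp(2mk(4+\log T)/T)$ polynomials belong to this tuple. Multiplying the two bounds proves the proposition. ∎

Theorem C is the case $E=\mathbb Q$.

## 3. Irreducibility

For an algebraic number $\gamma$, let $M(\gamma)$ be the measure of its primitive minimal polynomial in $\mathbb Z[x]$.

**Lemma 4.** *There is $M_0=M_0(\eta,H)>1$ with the following property. If $\xi_0,\dots,\xi_{N-1}$ are independent and spread, $M(\gamma)\ge M_0$, and $y\in\mathbb C$, then*
$$\mathbb P\Big(\sum_{i<N}\xi_i\gamma^i=y\Big)\le e^{-\eta N/2}.$$

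*Proof.* Choose $T\ge2$ with $(4+\log T)/T\le\eta/2$, and put $M_0=H\sqrt T$. Let $Z$ be the number of $D\in\mathbb Z[x]$, including $0$, with $\deg D<N$, $D(\gamma)=0$ and $\|D\|_2\le H\sqrt N$.

Let $g$ be the primitive minimal polynomial of $\gamma$, and put $q=\prod(1-\beta_jz)$ as in (2). By Gauss's lemma, each such $D$ equals $gh$ with $h\in\mathbb Z[x]$. Moreover
$$\|qh\|_2^2=\|D\|_2^2/M(g)^2\le N/T.$$
Lemma 2 gives $Z\le e^{\eta N/2}$.

Sample the $\xi_i$ as follows. Put each index in a set $S$ independently with probability $2\eta$. For $i\in S$, choose $\xi_i$ uniformly from its two distinguished values. For $i\notin S$, use the remaining part of its law, normalized.

Condition on $S$ and on the $\xi_i$ with $i\notin S$. Any two solutions of the equation then differ by one of the $Z$ polynomials above. So the probability in question is at most
$$Z\,\mathbb E\,2^{-|S|}=Z(1-\eta)^N\le e^{-\eta N/2}.\qquad∎$$

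If $g$ is irreducible of degree $d\le n$ and has a root $\gamma\ne0$, then $\gamma,\dots,\gamma^{d-1}$ are linearly independent over $\mathbb Q$. Conditioning on all coefficients except $a_1,\dots,a_{d-1}$ gives
$$\mathbb P(g\mid f)\le e^{-\eta(d-1)}.\tag{6}$$

Put $\lambda=(\log n/\log\log n)^3$. The next lemma passes to a power of $\gamma$, as in [BV, Lemma 40] and [K].

**Lemma 5.** *If $g$ is irreducible in $\mathbb Z[x]$, $1\le\deg g\le n$ and $M(g)>1$, then $\mathbb P(g\mid f)\le e^{-cn/\lambda}$.*

*Proof.* Dobrowolski's theorem [Do] gives $\log M(g)\ge c_1/\lambda$ with an absolute $c_1>0$.

Let $\gamma$ be a root of $g$. Call two roots *$s$-equivalent* if their $s$-th powers agree. Every class has size $d_s=[\mathbb Q(\gamma):\mathbb Q(\gamma^s)]$. If $s$ and $t$ are coprime, an $s$-class and a $t$-class share at most one root, so $d_{st}\ge d_sd_t$. Hence at most $\log_2n$ primes $s$ have $d_s>1$.

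Put $A=(\log M_0)/c_1$. For large $n$, the interval $[A\lambda,2A\lambda]$ contains more than $\log_2n$ primes. Choose one, $s$, with $d_s=1$. The quantity $\log M(\gamma)/\deg\gamma$ is the Weil height, which is multiplied by $s$ on taking $s$-th powers. So $M(\gamma^s)=M(\gamma)^s\ge M_0$.

Let $N=\lfloor(n-1)/s\rfloor$. Condition on all coefficients except $a_s,a_{2s},\dots,a_{Ns}$, and apply Lemma 4 to $\gamma^s$. This gives $\mathbb P(f(\gamma)=0)\le e^{-\eta N/2}$. ∎

**Proof of Theorem B(2).** Fix $T\ge T_0$ with $C_0\log\log T/\log T\le\eta/4$, and put
$$\varepsilon=\frac1{8H^2T^2}.\tag{7}$$
We keep these values for the rest of the paper.

Suppose $M(f)\le\varepsilon n$ and $f$ has at least two noncyclotomic irreducible factors. Since $a_0\ne0$, one of them, taken primitive in $\mathbb Z[x]$, satisfies $1<M(g)\le\sqrt n/T$. We sum $\mathbb P(g\mid f)$ over all such $g$ of degree at most $n$.

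By Theorem C there are at most $e^{\eta n/4}$ of them. By Lemma 4, those with $M(g)\ge M_0$ contribute at most $e^{\eta n/4}e^{-\eta(n-1)/2}$.

For the others, use the geometric mean of the bounds in (6) and Lemma 5. They contribute at most
$$e^{-cn/(2\lambda)}\sum_{d\ge1}\mathcal N(d,M_0)\,e^{-\eta(d-1)/2}.$$
The series converges because $\mathcal N(d,M_0)=e^{o(d)}$ by Theorem C.

Finally, if $f$ has no noncyclotomic factor, then $M(f)=|a_n|\le H$. By (1), this has probability at most $\mathcal N(n,H)e^{-\eta(n-1)}$, which is exponentially small. ∎

The estimate for cyclotomic factors is standard (cf. [BV]). We include it for our model.

**Lemma 6.** *We have $\mathbb P(f(1)f(-1)=0)\ll n^{-1/2}$, and $\mathbb P(\Phi_k\mid f\text{ for some }k\ge3)\ll1/n$.*

*Proof.* By the Kolmogorov–Rogozin inequality [R], a sum of $N$ independent spread variables takes any given value with probability $O(N^{-1/2})$.

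For $k\le\sqrt n$, consider the independent sums $S_j=\sum_{i\equiv j\ (k)}a_i$ for $0\le j<k$. If $\Phi_k\mid f$, then $S_0,\dots,S_{\varphi(k)-1}$ are determined by the other sums. So
$$\mathbb P(\Phi_k\mid f)\le(Ck/n)^{\varphi(k)/2}.$$
This handles the finitely many $k$ with $\varphi(k)<6$. Every other $k\le\sqrt n$ contributes $O(n^{-3/2})$. For $k>\sqrt n$, use (6) and $\varphi(k)\ge\sqrt{k/2}$. ∎

## 4. Equidistribution and a sieve

Put $\delta=\exp(-n^{2/5})$. The next lemma is a version, for general finite rings, of the Fourier estimate in [Sh, §2.3].

**Lemma 7.** *Let $R$ be a finite quotient ring of $\mathbb Z[x]$ in which $x$ is a unit. Suppose that:*

- *$QR=0$ for a positive integer $Q\le n^{1/12}$ with no prime factor $\le H$;*
- *$1,x,\dots,x^{D-1}$ generate $R$ additively, where $D\le n^{1/3}$.*

*Then the image of $f$ takes each value in $R$ with probability between $(1-\delta)/|R|$ and $(1+\delta)/|R|$.*

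*Proof.* Let $\chi$ be a nontrivial additive character of $R$. Since $x$ is a unit, any $D$ consecutive powers of $x$ generate $R$ additively. So at least $\lfloor(n-1)/D\rfloor\ge n/(4D)$ indices $1\le j<n$ have $\chi(x^j)\ne1$.

For such $j$, let $b,b'$ be the distinguished values of $a_j$. Since $b-b'$ is coprime to $Q$, the number $\zeta=\chi(x^j)^{b-b'}$ is a $Q$-th root of unity different from $1$. Thus
$$|\mathbb E\chi(a_jx^j)|\le1-2\eta+\eta|1+\zeta|\le1-2\eta\big(1-\cos(\pi/Q)\big)\le1-4\eta/Q^2.$$
By independence, $|\mathbb E\chi(f)|\le e^{-\eta n/(DQ^2)}\le e^{-\eta\sqrt n}$. Fourier inversion gives a relative error of at most $|R|e^{-\eta\sqrt n}\le Q^De^{-\eta\sqrt n}\le\delta$. ∎

We use Selberg's sieve in the following form.

**Lemma 8.** *Let $(A_i)_{i\in I}$ be finitely many events. Let $0<\rho_i\le1/2$, $w_i>0$ and $W\ge2\sum_i\rho_iw_i$. Write $w(J)=\sum_{i\in J}w_i$ and $\mathcal J=\{J\subseteq I:w(J)\le W\}$.*

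*Suppose that, whenever $w(J)\le2W$, each value of $(1_{A_i})_{i\in J}$ has probability within a factor $1\pm\delta$ of its probability for independent events of probabilities $\rho_i$. Then*
$$\mathbb P(\text{no }A_i\text{ occurs})\le2\prod_i(1-\rho_i)+\delta|\mathcal J|^2.$$

*Proof.* Put
$$h(J)=\prod_{i\in J}\frac{\rho_i}{1-\rho_i},\qquad X_J=\prod_{i\in J}\frac{\rho_i-1_{A_i}}{1-\rho_i},\qquad G=\sum_{J\in\mathcal J}h(J)\ge1.$$
Then $|X_J|\le1$. For independent events, $\mathbb EX_JX_{J'}$ would equal $h(J)$ if $J=J'$ and $0$ otherwise. For $J,J'\in\mathcal J$, the true value differs from this by at most $\delta$.

If no $A_i$ occurs, then $\sum_{J\in\mathcal J}X_J=G$. Taking second moments, this has probability at most $1/G+\delta|\mathcal J|^2$.

Finally, form a random set by including each $i$ independently with probability $\rho_i$. It lies in $\mathcal J$ with probability $G\prod_i(1-\rho_i)$. By Markov's inequality this is at least $1/2$. ∎

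## 5. A transposition

For a prime $p>H$, write $\bar f$ for $f\bmod p$. It has degree $n$ and nonzero constant term. The letter $\psi$ denotes a monic irreducible polynomial in $\mathbb F_p[x]$ other than $x$, and $|\psi|=p^{\deg\psi}$. There are at most $p^d/d$ such polynomials of degree $d$. Put $z=n^{1/150}$.

**Lemma 9.** *Uniformly for primes $H<p\le z$,*
$$\mathbb P\big(\psi^2\mid\bar f\text{ for some }\psi\text{ with }|\psi|>z^2\big)\ll z^{-2}.$$

*Proof.* Put $N=\lfloor n^{1/4}\rfloor$. If $\deg\psi\le N$, Lemma 7 gives $\mathbb P(\psi^2\mid\bar f)\le2|\psi|^{-2}$. These $\psi$ contribute at most $2\sum_{p^d>z^2}p^{-d}\le4z^{-2}$.

For $\deg\psi>N$, condition on all $a_i$ with $p\nmid i$. This determines $\bar f'$. The probability that $\bar f'=0$ is at most $(1-\eta)^{(n-1)/2}$. If $\bar f'\ne0$, it has at most $n$ irreducible factors, and any $\psi$ with $\psi^2\mid\bar f$ is one of them.

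Fix such a factor of degree greater than $N$, with root $\theta$. Then $\theta^p$ is also a root, so $\theta^p,\theta^{2p},\dots,\theta^{Np}$ are linearly independent over $\mathbb F_p$. Note that $Np<n$. Given all other coefficients, the equation $\bar f(\theta)=0$ therefore determines $a_p,a_{2p},\dots,a_{Np}$ modulo $p$. So it has conditional probability at most $(1-\eta)^N$.

The factors of degree greater than $N$ thus contribute at most $(1-\eta)^{(n-1)/2}+n(1-\eta)^N\ll z^{-2}$. ∎

**Proof of Theorem B(1).** For a prime $H<p\le z$, let $A_p$ be the event that there is $c\in\{1,\dots,p-1\}$ such that:

- writing $f=\sum_ju_j(x-c)^j$, we have $p\mid u_0$, $p^2\nmid u_0$, $p\mid u_1$ and $p\nmid u_2$;
- $\psi^2\nmid\bar f$ for every $\psi\ne x-c$ with $|\psi|\le z^2$.

*Some $A_p$ occurs with high probability.* Choose monic lifts $\tilde\psi\in\mathbb Z[x]$, taking $x-c$ for the linear ones. The event $A_p$ depends only on the image of $f$ in
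$$R_p=(\mathbb Z/p^2)[x]\Big/\Big(\prod_{|\psi|\le z^2}\tilde\psi^3\Big)\cong\prod_{|\psi|\le z^2}(\mathbb Z/p^2)[x]/(\tilde\psi^3).$$
The modulus has degree at most $3\sum_{p^d\le z^2}p^d\le6z^2$.

Different values of $c$ give disjoint events. So a uniform element of $R_p$ satisfies the conditions with probability
$$\rho_p=\sum_{c=1}^{p-1}\frac{(1-1/p)^2}{p^2}\prod_{\substack{|\psi|\le z^2\\ \psi\ne x-c}}\big(1-|\psi|^{-2}\big).$$
The corresponding product over all monic irreducible polynomials equals $1-1/p$. Hence
$$\frac{(1-1/p)^4}{p}\le\rho_p\le\frac1p.$$

Apply Lemma 8 with $w_p=\log p$ and $W=3\log z$. Mertens' estimate gives $W\ge2\sum\rho_pw_p$. If $w(J)\le2W$, the ring $\prod_{p\in J}R_p$ is a quotient of $\mathbb Z[x]$ by the Chinese remainder theorem. It satisfies the hypotheses of Lemma 7 with $Q\le z^{12}$ and $D\le6z^2$. This verifies the hypothesis of Lemma 8. Since $|\mathcal J|\le z^3$,
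$$\mathbb P(\text{no }A_p\text{ occurs})\le2\prod_{H<p\le z}(1-\rho_p)+\delta z^6\ll\frac1{\log n}.$$

The exceptional events in Lemma 9 have total probability $O(1/z)$. So, with probability $1-O(1/\log n)$, there are $p$ and $c$ such that $p$ divides $f(c)$ exactly once and
$$\bar f=(x-c)^2\,\bar v,\qquad\bar v\text{ squarefree},\quad\bar v(c)\ne0.$$

*Such a prime gives a transposition.* By Hensel's lemma, $f=uv$ in $\mathbb Z_p[x]$, where $u$ is a monic quadratic lifting $(x-c)^2$. As $v(c)$ is a unit, $u(x+c)$ is Eisenstein. So $u$ stays irreducible over the maximal unramified extension of $\mathbb Q_p$. Over that extension $v$ splits into distinct linear factors. Thus $f$ is separable, and an element of inertia swaps the roots of $u$ and fixes all other roots.

Since $\operatorname{Gal}(f)$ contains an odd permutation, $\operatorname{disc}f$ is not a square. ∎

## 6. Primitivity

We now prove Theorem B(3). Suppose $f$ is irreducible, let $\alpha$ be a root, and put $F=\mathbb Q(\alpha)$. The Galois group is imprimitive exactly when there is a field $\mathbb Q\subsetneq E\subsetneq F$. Write
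$$m=[E:\mathbb Q],\qquad k=[F:E],\qquad L=(\log n)^5.$$
Then $mk=n$ and $m,k\ge2$.

### Small blocks: $k\le L$

We use the degrees of the factors of $f$ at one prime, in the spirit of [ŁP, BK]. Fix a prime $H<p\le2H$. Call $\psi$ *medium* if $n^{1/8}\le\deg\psi\le n^{1/4}$. We claim that, with probability $1-O(Ln^{-1/16})$, all of the following hold.

- **(a)** For every $2\le k\le L$, some medium $\psi$ with $k\nmid\deg\psi$ divides $\bar f$.
- **(b)** There are no distinct $\psi_1,\psi_2$ dividing $\bar f$ with $\psi_1$ medium and $\deg\psi_2=(j/i)\deg\psi_1$ for integers $1\le i,j\le L$.
- **(c)** There is no monic $h$ with $h^2\mid\bar f$ and $n^{1/9}\le\deg h\le Ln^{1/4}$.

For (a), fix $k$. Apply Lemma 8 to the events $\psi\mid\bar f$, for medium $\psi$ with $k\nmid\deg\psi$. Take $\rho_\psi=|\psi|^{-1}$, $w_\psi=\deg\psi$ and $W=2n^{1/4}$. Lemma 7 supplies the hypothesis, and $|\mathcal J|\le p^{W+1}$. By the prime polynomial theorem,
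$$\sum_\psi\rho_\psi=\sum_{\substack{n^{1/8}\le\ell\le n^{1/4}\\k\nmid\ell}}\frac1\ell+O(1)\ge\frac{\log n}{16}-O(1).$$
So the failure probability is $O(n^{-1/16})$ for each $k$.

By Lemma 7 and a union bound, (b) fails with probability at most
$$2\sum_{\ell\ge n^{1/8}}\ \sum_{i,j\le L}\frac{i}{j\ell^2}\ll L^3n^{-1/8}.$$
In the same way, (c) fails with probability at most $2\sum_{d\ge n^{1/9}}p^{-d}$; only $h$ with $h(0)\ne0$ can occur. This proves the claim.

Assume (a)–(c), and suppose $E$ exists with $k\le L$. Take $\psi_1$ as in (a), of degree $\ell$. By (c) it is a simple factor of $\bar f$. So it lifts to an irreducible factor $f_1$ of $f$ over $\mathbb Z_p$. This corresponds to a place $w_1$ of $F$ with $[F_{w_1}:\mathbb Q_p]=\ell$.

Let $v$ be the place of $E$ below $w_1$, and put $i=[F_{w_1}:E_v]$. Then $i\le k$ and $i\mid\ell$. As $k\nmid\ell$, we have $i<k$. Since $\sum_{w\mid v}[F_w:E_v]=k$, there is another place $w_2$ above $v$. Put $j=[F_{w_2}:E_v]\le k$.

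The place $w_2$ gives a monic irreducible factor $f_2\ne f_1$ of $f$ in $\mathbb Z_p[x]$, of degree $j\ell/i$. By Hensel's lemma, $\bar f_2=\psi_2^e$ for some $\psi_2$ and $e\ge1$.

If $e=1$, then $\psi_2\ne\psi_1$ because $\psi_1$ is simple. This contradicts (b). If $e\ge2$, then $h=\psi_2^{\lfloor e/2\rfloor}$ has degree between $n^{1/8}/(3L)$ and $Ln^{1/4}$. This contradicts (c).

### Large blocks: $k>L$

We count all irreducible $f$ with leading coefficient $a_n$ and $M(f)\le\varepsilon n$ for which such an $E$ exists. Here $m<n/L$. By Gauss's lemma over number fields, $a_n\prod_{\beta\in S}(x-\beta)$ has algebraic integer coefficients for every set $S$ of roots of $f$.

*The number of fields $E$.* The coefficients of $f(x)/(x-\alpha)$ are
$$a_n,\quad a_n\alpha+a_{n-1},\quad a_n\alpha^2+a_{n-1}\alpha+a_{n-2},\quad\dots$$
Replacing the first by $1$ gives $n$ integers of $F$ with discriminant $\operatorname{disc}f$. By Mahler's inequality [M],
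$$|\operatorname{disc}E|^k\le|\operatorname{disc}F|\le|\operatorname{disc}f|\le n^nM(f)^{2n-2}\le n^{3n}.$$
Hence $|\operatorname{disc}E|\le n^{3m}$.

Couveignes [C, Theorem 2] proved that there is an absolute constant $B$ with the following property. For $m\ge B$, the number of isomorphism classes of fields of degree $m$ and absolute discriminant at most $X$ is at most $m^{Bm\log^3m}X^{B\log^3m}$. For $m<B$ we use Schmidt's bound $O_m(X^{(m+2)/4})$ [Sc]. So, for each $m$, the number of possible $E$ is at most
$$\exp(O(m\log^4n))\le\exp(O(n/\log n)).$$

*The number of $f$ for a given $E$.* Let $g$ be $a_n$ times the monic minimal polynomial of $\alpha$ over $E$. Then $g\in\mathcal O_E[x]$ has degree $k$, and
$$\prod_\sigma\sigma(g)=a_n^{m-1}f.$$
So $g$ determines $f$. Also $1\le M(\sigma(g))\le M(f)\le n$.

Let $M_\sigma$ be the least power of $2$ with $M_\sigma\ge M(\sigma(g))$. There are at most $(2+\log_2n)^m=e^{o(n)}$ possible tuples $(M_\sigma)$. Their geometric mean satisfies $\bar M\le2H(\varepsilon n)^{1/m}$. We check that $\bar M\le\sqrt k/T$ for large $n$.

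- If $m=2$, this follows from (7) and $n=2k$.
- If $3\le m\le\log n$, then $\bar M\le2Hn^{1/3}$, while $k\ge n/\log n$.
- If $m>\log n$, then $\bar M\le2eH$, while $k>L$.

By Proposition 3 and the choice of $T$, each tuple accounts for at most $e^{\eta n/4}$ polynomials $g$.

Summing over $m$, $E$ and $(M_\sigma)$ gives at most $e^{\eta n/4+o(n)}$ polynomials $f$. By (1), their total probability is exponentially small. Together with the case of small blocks, this proves Theorem B(3). ∎

## 7. Proof of Theorem A

Since $\mu$ has at least two atoms, $(*)$ holds for some $\eta$ and $H$ independent of $n$.

Since $\mu$ has finite mean, we have $\sum|a_i|=O(n)$ and $\max|a_i|=o(n)$ in probability. Therefore
$$M(f)^2\le\|f\|_2^2\le\max_i|a_i|\cdot\sum_i|a_i|=o(n^2)$$
in probability, and $\mathbb P(M(f)>\varepsilon n)\to0$. If $\mu$ has finite variance, then $\mathbb E\|f\|_2^2=O(n)$, so this probability is $O(1/n)$.

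By Theorem B(2) and Lemma 6,
$$0\le\mathbb P(f\text{ is reducible})-\mathbb P\big(f(1)f(-1)=0\big)\le\mathbb P(M(f)>\varepsilon n)+O(1/n).$$

A primitive subgroup of $S_n$ that contains a transposition is $S_n$. So Theorem B(1), Theorem B(3) and Lemma 6 give
$$\mathbb P\big(f\text{ is reducible or }\operatorname{Gal}(f)\ne S_n\big)\le\mathbb P(M(f)>\varepsilon n)+O(1/\log n).$$
All the assertions follow. ∎
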